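\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Watts' formula for the critical Ising model\\ with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

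\begin{document}
\maketitle

\begin{abstract}
We compute the scaling limit of the probability that the plus spins of the critical Ising model with free boundary conditions cross a conformal rectangle in both directions. This is the Ising analogue of Watts' formula for percolation. We prove that the limit solves the eleventh-order differential equation proposed for it by Lapalme and Saint-Aubin (2001), and we determine which solution it is, with all constants. The main step is an exact formula for the probability that an Ising interface joins two opposite sides. We obtain it by fusing three marked points in a martingale observable of $\SLE_3(-\frac32,-\frac32)$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Crossing probabilities were among the first quantities on which the conformal invariance of a critical lattice model was tested. For percolation in a rectangle, Langlands, Pouliot and Saint-Aubin~\cite{LPS94} measured the probability $\pi_h$ of a horizontal crossing and the probability $\pi_{hv}$ of simultaneous horizontal and vertical crossings. Cardy~\cite{Car92} predicted the first and Watts~\cite{Wat96} the second. Smirnov~\cite{Smi01} proved Cardy's formula on the triangular lattice. Watts' formula needed a separate argument, which was found by Dub\'edat~\cite{Dub06}. A second proof, due to Schramm, appears in~\cite{SW11}.

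Langlands, Lewis and Saint-Aubin~\cite{LLS00} measured the same two probabilities for the plus spins of the critical Ising model with free boundary conditions. Lapalme and Saint-Aubin~\cite{LS01} refined the measurements and proposed differential equations coming from singular vectors of the Virasoro algebra. Their sixth-order equation fits the data for $\pi_h$ but not those for $\pi_{hv}$, for which they suggested an equation of order eleven. They could select a solution of the latter only by a six-parameter fit, and they regarded this evidence as much less convincing.

On the rigorous side, Benoist, Duminil-Copin and Hongler~\cite{BDH16}, building on~\cite{HK13}, proved that the exploration path for free boundary conditions converges to $\SLE_3(-\frac32,-\frac32)$. They deduced that $\pi_h$ has a conformally invariant limit, without giving a formula. The exact Ising crossing formulas of~\cite{BBK05,Izy15,PW23} concern boundary conditions that change at the marked points, so that the event is decided by finitely many prescribed interfaces. To our knowledge, no formula for $\pi_{hv}$ has been proved or conjectured, and the eleventh-order equation has remained open.

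In this paper we settle both questions. Our strategy comes from Cai's derivation of the boundary four-point connectivities of conformal loop ensembles~\cite{Cai26}. There, a four-point quantity is realized as the limit of SLE martingale observables when two marked points collide. The limit solves a higher-order null-vector equation by Dub\'edat's fusion~\cite{Dub15}, and it is then identified in a basis of Frobenius series. We split one corner of the rectangle into three points, solve a second-order equation in this larger space of configurations, and fuse the three points again. The new difficulty is that our event depends on which side of the boundary the curve touched last, so that no single observable describes it. We use two observables and switch between them at boundary visits.

\subsection{Simultaneous crossings in the Ising model}

Let $\Omega$ be a Jordan domain with boundary points $a,b,c,d$ in counterclockwise order. We call $[ab],[bc],[cd],[da]$ the bottom, right, top and left sides. Let $\lambda\in(0,1)$ be such that $(\Omega;d,a,b,c)$ is conformally equivalent to $(\hH;0,\lambda,1,\infty)$. For a Euclidean rectangle, $\lambda\to0$ as the left and right sides move apart.

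As in~\cite{BDH16}, approximate $\Omega$ by simply connected subgraphs $\Omega^\delta$ of $\delta\Z^2$ whose boundaries converge as curves, together with the marked points. Let $\P^\delta$ be the critical Ising measure on $\Omega^\delta$ with free boundary conditions. Write $\sH^\pm$ for the event that a nearest-neighbor path of $\pm$ spins joins the left and right sides, and $\sV^\pm$ for the same event with the top and bottom sides. A star, as in $\sH^{-\star}$, means that diagonal steps are allowed. The event $\sH^+\cap\sH^{-\star}$ says that an interface joins the left and right sides.

Define
\begin{equation}\label{eq:V}
\begin{aligned}
V_{5/2}(\lambda)&=\lambda^{5/2}\Big\langle\prod_{i=1}^2(1-\lambda x_i)^{-1/2}(1-\lambda sx_i)^{-2}\Big\rangle_2,\\
V_6(\lambda)&=\lambda^{6}\Big\langle\prod_{i=1}^3(1-\lambda sx_i)^{-2}(1-\lambda zx_i)^{-2}\Big\rangle_3 .
\end{aligned}
\end{equation}
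Here all variables range over $(0,1)$, and $\langle\cdot\rangle_2$, $\langle\cdot\rangle_3$ are the averages under the probability densities proportional to
\[
\big(s(1-s)\big)^{2/3}(x_1x_2)^{-1/2}|x_1-x_2|^{3/2}
\quad\text{and}\quad
\mathbf 1_{s<z}\,(sz)^{2/3}(z-s)^{8/3}\prod_{i=1}^3x_i^{-1/2}\prod_{i<j}|x_i-x_j|^{3/2},
\]
respectively. Both averages are power series in $\lambda$ with positive coefficients, convergent for $|\lambda|<1$. They begin with $1+\frac54\lambda$ and $1+3\lambda$. Set
\begin{equation}\label{eq:X}
X(\lambda)=\frac{\sqrt3}{4\pi}\left(\log\frac1{1-\lambda}-\frac{9\pi\,\Gamma(\frac34)^2}{140\,\Gamma(\frac14)^2}\,V_{5/2}(\lambda)-\frac{V_6(\lambda)}{294294}\right).
\end{equation}

\begin{theorem}\label{thm:main}
We have $\lim_{\delta\to0}\P^\delta[\sH^+\cap\sH^{-\star}]=X(\lambda)$, and
\begin{equation}\label{eq:watts}
\pi_{hv}(\lambda):=\lim_{\delta\to0}\P^\delta[\sH^+\cap\sV^+]=\frac{1-X(\lambda)-X(1-\lambda)}2 .
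\end{equation}
\end{theorem}

By planar duality, $\pi_h=\pi_{hv}+X=\frac12(1+X(\lambda)-X(1-\lambda))$. Thus $\pi_h$ sees only the part of $X$ that is odd under $\lambda\mapsto1-\lambda$, while $\pi_{hv}$ is given by the even part. In particular, $\pi_{hv}$ cannot be read off from $\pi_h$.

For a square,~\eqref{eq:watts} gives $\pi_{hv}\approx0.4057$. The table compares numerical values of~\eqref{eq:watts} with the triangular-lattice simulations of~\cite[Table 3]{LS01}, whose quoted accuracy is about $4\times10^{-4}$. It plays no role in the proofs.
\begin{center}
\begin{tabular}{l|cccc}
aspect ratio & 1.010 & 1.155 & 1.732 & 2.309\\ \hline
formula~\eqref{eq:watts} & 0.4057 & 0.3997 & 0.3267 & 0.2468\\
simulation & 0.4058 & 0.3996 & 0.3269 & 0.2469
\end{tabular}
\end{center}

\subsection{The differential equation and the SLE formula}\label{sec:intro-ode}

The Verma module of central charge $\frac12$ and highest weight $0$ has a singular vector at level $11$, unique up to a scalar. Write it as $\chi_{11}$ applied to the highest weight vector, where $\chi_{11}$ is a noncommutative polynomial in $L_{-1},L_{-2},\dots$. For real $d<a<b<c$, put
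\begin{equation}\label{eq:L}
\lambda=\frac{(a-d)(c-b)}{(b-d)(c-a)},\qquad \cL_{-n}=-\sum_{x\in\{a,b,d\}}(x-c)^{1-n}\partial_x .
\end{equation}
The equation of Lapalme and Saint-Aubin is
\begin{equation}\label{eq:ode}
\chi_{11}(\cL_{-1},\cL_{-2},\dots)\,f(\lambda)=0 .
\end{equation}
It is a Fuchsian ODE of order eleven in $\lambda$. It is written out in~\cite[Section 3.2]{LS01}, and its exponents at $0$ are $0,0,\frac16,\frac16,\frac12,1,\frac53,\frac53,\frac52,\frac{14}3,6$. We use only the definition~\eqref{eq:ode}, not the expanded coefficients.

\begin{theorem}\label{thm:ode}
The functions $X$ and $\pi_{hv}$ solve~\eqref{eq:ode}. The functions $V_{5/2}$ and $V_6$ are its Frobenius solutions at $0$ with exponents $\frac52$ and $6$.
\end{theorem}

Theorem~\ref{thm:main} follows from a statement about SLE. Let $\gamma$ be an $\SLE_3(-\frac32,-\frac32)$ in $\Omega$ from $a$ to $c$, with force points on both sides of $a$. Let $\tau$ be the first time it hits $[bc]\cup[cd]$. Let $\cE$ be the event that $\gamma(\tau)\in[bc]$ and that the last boundary point visited before time $\tau$ lies on $[da]$.

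\begin{theorem}\label{thm:sle}
We have $\P[\cE]=\frac12X(\lambda)$.
\end{theorem}

\subsection{Discussions}

Map $c$ to $\infty$. The state of the Loewner chain consists of the driving point $w$, the force points $u\le w\le v$, and the images of $d$ and $b$. The conditional probability of $\cE$ is one function $P^L$ of the state if the last boundary visit was on the left, and another function $P^R$ if it was on the right. Both solve the same second-order PDE. The function $P^L$ must be smooth at $w=u$, the function $P^R$ must be smooth at $w=v$, and the two must agree on both sets. We write down Coulomb gas integrals with these properties and check their boundary values. The matching rests on a residue identity, Proposition~\ref{prop:glue}, which also produces the factor $\sqrt3/4\pi$ in~\eqref{eq:X}. Because the observables are explicit, we do not need the hypoellipticity arguments of~\cite{Dub15,Cai26}.

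Several ingredients are borrowed. Relating Watts' event to the last boundary visit of an exploration path goes back to the percolation proofs~\cite{Dub06,SW11}. Coulomb gas integrals with two kinds of screening charges are due to Dotsenko and Fateev~\cite{DF84}; see~\cite{SW05,KP20} for their use with SLE. Lapalme and Saint-Aubin mention such integrals as a possible way to solve their sixth-order equation. The constant $\sqrt3/4$ also occurs in the physics computation of Ising crossings of an annulus in~\cite{DJS10}.

The integrals exist because a neutrality condition on the charges has small integer solutions at $\kappa=3$. We make no claim about other values of $\kappa$.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:pde} constructs $P^L$ and $P^R$. Section~\ref{sec:fusion} shows that they form a martingale and takes the fusion limit. Section~\ref{sec:identify} identifies this limit and proves Theorems~\ref{thm:ode} and~\ref{thm:sle}. Appendix~\ref{app:discrete} deduces Theorem~\ref{thm:main}.

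\section{The exploration process and second-order PDEs}\label{sec:pde}

Throughout, $B(\cdot,\cdot)$ is the beta function and
\[
B_1=B(\tfrac14,\tfrac12),\qquad B_2=B(\tfrac23,\tfrac23),\qquad m=\frac{8\pi}{\sqrt3}.
\]
We work in $\hH$ with $c=\infty$ and $d<a<b$, so that $\lambda=(a-d)/(b-d)$.

\subsection{The exploration process}\label{sec:sle}

We use the following standard facts; see~\cite[Theorems 1.3 and 2.2, Remark 5.3]{MS16}, \cite[Theorem 1.6]{MW17} and~\cite[Section 2]{BDH16}.
\begin{enumerate}
\item[(a)] The driving function $w_t$ and the force points $u_t\le w_t\le v_t$ start from $a$ and satisfy, in integrated form,
\[
dw_t=\sqrt3\,d\beta_t-\frac32\Big(\frac1{w_t-u_t}+\frac1{w_t-v_t}\Big)dt,\qquad du_t=\frac{2\,dt}{u_t-w_t},\qquad dv_t=\frac{2\,dt}{v_t-w_t},
\]
where $\beta$ is a standard Brownian motion. The integrals converge absolutely, and the set of times with $w_t\in\{u_t,v_t\}$ has Lebesgue measure zero.
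\item[(b)] The curve $\gamma$ is simple and transient. Under the Loewner map $g_t$, the points $u_t$ and $v_t$ are the images of the leftmost and rightmost points of $\gamma[0,t]\cap\R$. For $t>0$, we have $w_t=u_t$ exactly when $\gamma(t)\in(-\infty,a)$, and $w_t=v_t$ exactly when $\gamma(t)\in(a,\infty)$.
\item[(c)] The curve meets each of these two half-lines in a nonempty set of Lebesgue measure zero. By scaling, both sets accumulate at $a$ and at $\infty$, and a given point $x\ne a$ is a.s.\ not visited.
\end{enumerate}
In particular $\tau<\infty$ and $\gamma(\tau)\notin\{b,d\}$. For $t<\tau$, put $d_t=g_t(d)$, $b_t=g_t(b)$ and $\bx_t=(d_t,u_t,w_t,v_t,b_t)$. The generator of $\bx_t$ is
\begin{equation}\label{eq:gen}
\cA=\frac32\partial_w^2-\frac32\Big(\frac1{w-u}+\frac1{w-v}\Big)\partial_w+\sum_{x\in\{d,u,v,b\}}\frac2{x-w}\partial_x .
\end{equation}
By the Loewner equation,
\begin{equation}\label{eq:monotone}
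u_t-d_t\ \text{is decreasing, while}\ v_t-u_t\ \text{and}\ b_t-u_t\ \text{are increasing.}
\end{equation}

\begin{lemma}\label{lem:exit}
Almost surely the following holds as $t\uparrow\tau$. If $\gamma(\tau)<d$, then $w_t-d_t\to0$. If $\gamma(\tau)>b$, then $b_t-w_t\to0$ and $(b_t-v_t)/(b_t-w_t)\to0$.
\end{lemma}

\begin{proof}
The first two limits say that $d$, respectively $b$, is swallowed at time $\tau$. Suppose that $x=\gamma(\tau)>b$. For $t$ close to $\tau$, the arc $\gamma[t,\tau)$ avoids $\R$, and $v_t=g_t(r)$ for a fixed $r<b$. The image $g_t(\gamma(t,\tau))$ is a crosscut of $\hH$ from $w_t$ to $g_t(x)>b_t$, so it separates $[v_t,b_t]$ from $(-\infty,w_t)$. Hence the preimage of any curve joining these two intervals starts on $[r,b]$ and comes within distance $\rho_t=\operatorname{diam}\gamma[t,\tau]$ of $x$. The extremal distance between the two intervals is therefore at least $\pi^{-1}\log((x-b)/\rho_t)$, which tends to infinity. This forces the last limit.
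\end{proof}

\subsection{Coulomb gas integrals}

To real points $x_j$ carrying charges $\sigma_j$ we attach the product and the weights
\begin{equation}\label{eq:Z}
Z=\prod_{j<k}|x_j-x_k|^{\sigma_j\sigma_k/6},\qquad h(\sigma)=\frac{\sigma(\sigma+1)}{12}.
\end{equation}
Note that $h(0)=h(-1)=0$, $h(3)=h(-4)=1$ and $h(-\frac32)=h(\frac12)=\frac1{16}$. Let $Z_0$ be the product for the three points $u,w,v$ with charges $-\frac32,2,-\frac32$.

For $d<u<w<v<b$ we define four functions by integrating $Z/Z_0$. The point $w$ always has charge $2$, the variables $s,z$ have charge $-4$, and the variables $y,y_i$ have charge $3$. The other charges and the domains of integration are as follows.
\begin{center}
\begin{tabular}{c|cccc|l}
 & $d$ & $u$ & $v$ & $b$ & domain\\ \hline
$F$ & $0$ & $-3/2$ & $-3/2$ & $-1$ & $d<y_1<y_2<u,\quad v<y_3<b<s<z$\\
$G$ & $0$ & $-3/2$ & $1/2$ & $0$ & $d<y_1<y_2<u,\quad v<s<z,\quad z>b$\\
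$A$ & $-1$ & $-3/2$ & $1/2$ & $0$ & $d<y<u,\quad z>b$\\
$D$ & $0$ & $1/2$ & $1/2$ & $0$ & $z>b$
\end{tabular}
\end{center}
To write them out, put
\begin{align*}
\varphi(y)&=|y-w|\,|y-u|^{-3/4}|y-v|^{-3/4}|y-b|^{-1/2},\\
\omega(y)&=|y-w|\,|y-u|^{-3/4}|y-v|^{1/4}|y-z|^{-2},\\
k(z)&=(v-w)^{2/3}(v-u)^{-1/2}(z-w)^{-4/3}(z-u)(z-v)^{-1/3},
\end{align*}
and $\Delta=\omega(y_1)\omega(y_2)(y_2-y_1)^{3/2}$. Then
\begin{align}
F&=\frac{(b-u)^{1/4}(b-v)^{1/4}}{(b-w)^{1/3}}\int\frac{(z-s)^{8/3}}{(\varphi(s)\varphi(z))^{4/3}}\prod_{i=1}^3\frac{\varphi(y_i)}{(s-y_i)^2(z-y_i)^2}\prod_{i<j}(y_j-y_i)^{3/2}\,d\by\,ds\,dz,\label{eq:F}\\
G&=\int_b^\infty k(z)\iint_{d<y_1<y_2<u}\Delta\int_v^z\frac{\omega(s)^{-4/3}\,ds}{(s-y_1)^2(s-y_2)^2}\,dy_1\,dy_2\,dz,\label{eq:G}\\
A&=\int_b^\infty k(z)\,\omega(d)^{-1/3}\int_d^u\omega(y)(y-d)^{-1/2}\,dy\,dz,\label{eq:A}\\
D&=\frac{(v-w)^{2/3}(w-u)^{2/3}}{(v-u)^{1/3}}\int_b^\infty(z-w)^{-4/3}(z-u)^{-1/3}(z-v)^{-1/3}\,dz.\label{eq:D}
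\end{align}
Counting exponents shows that all four are invariant under translations and dilations. For estimates we may therefore use the \emph{normalized coordinates}
\[
u=0,\qquad b=1,\qquad d=-\ell,\qquad \varepsilon=1-w,\qquad \theta=\frac{1-v}{1-w}.
\]
In these coordinates we write $y_i=-\eta_i$ for $i=1,2$, so that $0<\eta_2<\eta_1<\ell$.

\begin{lemma}\label{lem:bounds}
For each $\ell_0$ there is $C<\infty$ such that, in normalized coordinates with $\ell\le\ell_0$,
\[
F\le C\ell^{1/2},\qquad G\le C\ell,\qquad A\le C(w+\ell)^{2/3},\qquad D\le B_2\,(w/v)^{2/3}.
\]
Moreover, $F$ extends to a continuous function of $(\ell,\varepsilon,\theta)\in[0,\infty)\times[0,1]^2$, and its values are obtained by passing to the limit under the integral after the substitution in the proof.
\end{lemma}

\begin{proof}
In $F$, substitute $y_3=1-\varepsilon\theta\alpha$, $s=1+\varepsilon\xi$ and $z=s+\zeta$, with $\alpha\in(0,1)$ and $\xi,\zeta>0$. The factors involving only $w,v,b,y_3,s$, together with $(y_3-u)^{-3/4}\,dy_3\,ds$, become
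\begin{equation}\label{eq:near}
\frac{\xi^{2/3}}{(1+\xi)^{4/3}}\cdot\frac{\xi+\theta}{(\xi+\theta\alpha)^2}\cdot\frac{1-\theta\alpha}{(1-\varepsilon\theta\alpha)^{3/4}}\cdot\frac{d\alpha\,d\xi}{\alpha^{1/2}(1-\alpha)^{3/4}} .
\end{equation}
The third fraction is at most $1$. The second is at most $(1+\xi)/(\xi(\xi+\alpha))$, because $(\xi+\theta)/(\xi+\theta\alpha)$ increases with $\theta$. So~\eqref{eq:near} is bounded by
\[
\xi^{-1/3}(1+\xi)^{-1/3}\alpha^{-1/2}(1-\alpha)^{-3/4}(\xi+\alpha)^{-1}\,d\alpha\,d\xi .
\]
This is integrable: for $\xi\le1$ use $\xi+\alpha\ge\xi^{3/5}\alpha^{2/5}$, and for $\xi\ge1$ use $\xi+\alpha\ge\xi$.

The remaining factors are $s-u=s$, the expression
\[
z(z-w)^{-4/3}(z-v)(z-1)^{2/3}(z-s)^{8/3}(z-y_3)^{-2}\le z^2,
\]
and the factors containing $\eta_1,\eta_2$, whose product is at most $C(\eta_1\eta_2)^{-3/4}s^{-4}z^{-4}$. Together they are at most $C(\eta_1\eta_2)^{-3/4}(1+\zeta)^{-2}$. For fixed integration variables, the integrand is continuous in $(\varepsilon,\theta)\in[0,1]^2$. Both claims about $F$ follow, the second by dominated convergence.

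For the other three functions we use the substitution $x=v+(v-w)\xi$, with $x=s$ or $x=z$. It gives
\begin{equation}\label{eq:xi}
(v-w)^{2/3}(x-w)^{-4/3}(x-v)^{-1/3}dx=\xi^{-1/3}(1+\xi)^{-4/3}d\xi,\qquad x/v\le1+\xi .
\end{equation}
This measure has mass $B_2$ on $(0,\infty)$, and it integrates $(1+\xi)^{1/2}$.

In $G$, the factors containing $z$ are at most $z^{-2}$. The other factors containing $\eta_1,\eta_2$ are at most $\eta_2^{-3/4}(s+\eta_2)^{-3/4}$, whose integral over $\eta_1,\eta_2$ is at most $B_1\ell s^{-1/2}$. Hence $G$ is at most $B_1\ell$ times the integral of $(s/v)^{1/2}$ against~\eqref{eq:xi}.

In $A$, we have $z\,\omega(d)^{-1/3}\int_d^u\omega(y)(y-d)^{-1/2}dy\le C(w+\ell)^{2/3}$ for $z\ge1$, and $v^{-1/2}\le(z/v)^{1/2}$. Applying~\eqref{eq:xi} with $x=z$ gives the bound. Finally,
\begin{equation}\label{eq:Dxi}
D=\int_{\theta/(1-\theta)}^\infty w^{2/3}(vz)^{-1/3}\,\xi^{-1/3}(1+\xi)^{-4/3}\,d\xi,\qquad z=v+(v-w)\xi\ge v,
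\end{equation}
which gives the bound on $D$.
\end{proof}

\subsection{Smoothness and second-order PDEs}

Define the open sets
\[
O_L=\{d<u<v<b,\ d<w<v\},\qquad O_R=\{d<u<v<b,\ u<w<b\}.
\]
The first contains the configurations with $w=u$, and the second contains those with $w=v$.

\begin{lemma}\label{lem:smooth}
The function $F$ extends smoothly to $O_L\cup O_R$, and $G$ and $A$ extend smoothly to $O_L$. The function $D$ is smooth for $u<w<v$ and tends to $0$ as $w\downarrow u$ or $w\uparrow v$.
\end{lemma}

\begin{proof}
The claim about $D$ is clear from~\eqref{eq:D}. In the other integrals, each factor $|y_i-w|$ has exponent $1$. We extend it as the polynomial $w-y_i$ or $y_i-w$.

Parametrize each integration variable affinely between the ends of its range, using $b-v$ as the unit of length on unbounded ranges. The domain of integration is then fixed. Every other difference in the integrand is a linear combination of positive gaps between marked points, with nonnegative coefficients that depend only on the new variables. So its logarithmic derivatives of all orders are locally bounded, uniformly in those variables. The integrand without the polynomial factors is integrable, as one sees by comparing with a value of $w$ strictly between $u$ and $v$. We may therefore differentiate under the integral any number of times.
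\end{proof}

The next lemma replaces integration by parts, which would produce divergent boundary terms.

\begin{lemma}\label{lem:transport}
Let $J(\bx)=\int f(\bx,\by)\,d\by$ be an absolutely convergent integral over a domain defined by inequalities between the points $\bx,\by$. Suppose that all these points stay at positive distance from a further point $x_0$. Suppose that $f$ is a product of powers of differences of the points $\bx,\by,x_0$, multiplied by a polynomial in the quantities $(x_j-x_0)^{-1}$ and $(y_i-x_0)^{-1}$. Then for $\mathsf v(x)=(x-x_0)^{1-n}$ with $n\ge1$,
\[
\sum_j\mathsf v(x_j)\partial_{x_j}J=\int\Big(\sum_j\mathsf v(x_j)\partial_{x_j}f+\sum_i\partial_{y_i}\big(\mathsf v(y_i)f\big)\Big)d\by .
\]
Here absolute convergence refers to the integrand without its polynomial factor.
\end{lemma}

\begin{proof}
The flow $\phi_r$ of $\mathsf v$ preserves the order of the points for small $|r|$. So it maps the domain for $\bx$ onto the domain for $\phi_r(\bx)$, and
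\[
J(\phi_r(\bx))=\int f(\phi_r(\bx),\phi_r(\by))\prod_i\phi_r'(y_i)\,d\by .
\]
The difference quotients of $\mathsf v$ are bounded away from $x_0$. Hence the $r$-derivative of the integrand is dominated by a constant times the product of powers. Differentiate at $r=0$.
\end{proof}

\begin{proposition}\label{prop:pde}
On $\{d<u<w<v<b\}$ we have $\cA F=\cA G=\cA A=\cA D=0$.
\end{proposition}

\begin{proof}
Suppose that $w$ has charge $2$ in~\eqref{eq:Z}, and let $j$ range over the other points. With $e_j=(x_j-w)^{-1}$,
\[
\frac{3\,\partial_w^2Z}{2Z}=\frac16\Big(\sum_j\sigma_je_j\Big)^2-\frac12\sum_j\sigma_je_j^2,\qquad
\sum_j\frac{2e_j\,\partial_{x_j}Z}{Z}=\frac23\sum_j\sigma_je_j^2-\frac13\sum_{j<k}\sigma_j\sigma_ke_je_k .
\]
Adding these gives the second-order BPZ equation
\[
\frac32\partial_w^2Z+\sum_j\big(2e_j\partial_{x_j}-2h(\sigma_j)e_j^2\big)Z=0 .
\]
It holds for $Z_0$ too, and $3\partial_w\log Z_0$ is the drift in~\eqref{eq:gen}. In every row of the table, $u$ and $v$ have weight $\frac1{16}$, $d$ and $b$ have weight $0$, and the integration variables have weight $1$. Hence $f=Z/Z_0$ satisfies
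\[
\cA f+\sum_x\partial_x\Big(\frac{2f}{x-w}\Big)=0,
\]
where $x$ runs over the integration variables. These variables stay away from $w$. Now integrate and apply Lemma~\ref{lem:transport} with $x_0=w$ and $n=2$.
\end{proof}

\subsection{Matching the two observables}

Let $S$ be defined by~\eqref{eq:G} with $\int_v^z ds$ replaced by the Hadamard finite part of $\int_w^vds$. To make this explicit, put
\[
R(s)=(s-u)(z-s)^{8/3}(s-y_1)^{-2}(s-y_2)^{-2}.
\]
Since $B(-\frac13,\frac23)=-B_2$, the finite part equals $(v-w)^{-2/3}\mathcal R$, where
\[
\mathcal R=-B_2R(w)+\int_0^1r^{-4/3}(1-r)^{-1/3}\big(R(w+r(v-w))-R(w)\big)\,dr .
\]
The power of $v-w$ cancels the one in $k(z)$, so
\begin{equation}\label{eq:S}
S=(v-u)^{-1/2}\int_b^\infty(z-w)^{-4/3}(z-u)(z-v)^{-1/3}\iint_{d<y_1<y_2<u}\Delta\,\mathcal R\,dy_1\,dy_2\,dz .
\end{equation}
The function $R$ is smooth on $(u,b)$. Its derivatives are $O(z^{8/3})$ for $z\ge b$, locally uniformly, so the integrand in $z$ is $O(z^{-2})$. By the argument of Lemma~\ref{lem:smooth},~\eqref{eq:S} defines a smooth function on $O_R$.

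\begin{proposition}\label{prop:glue}
On $\{d<u<w<v<b\}$ we have $G+S=m\,(B_1D-A)$.
\end{proposition}

\begin{proof}
Fix $z,y_1,y_2$. Let $J_G$ and $J_S$ be the $s$-integrals in $G$ and $S$. Consider
\[
q(s)=(w-s)^{-4/3}(v-s)^{-1/3}(z-s)^{8/3}\,\frac{u-s}{(s-y_1)^2(s-y_2)^2},
\]
with principal branches. The three non-integer exponents add up to $1$, so $q$ is meromorphic on $\C\setminus[w,z]$. It is $O(|s|^{-2})$ at infinity. On the upper side of the cut, $q/|q|$ equals $-e^{4\pi i/3}$ on $(w,v)$ and $-e^{5\pi i/3}$ on $(v,z)$. Both numbers have imaginary part $\sqrt3/2$. The counterclockwise integral of $q$ around the cut is therefore $-i\sqrt3(J_G+J_S)$, where the small circle around $w$ produces the finite part. By the residue theorem,
\[
J_G+J_S=\frac{2\pi}{\sqrt3}\Big(\Res_{y_1}q+\Res_{y_2}q\Big).
\]

For $s<u$ we have $q(s)=\omega(s)^{-4/3}(s-y_1)^{-2}(s-y_2)^{-2}$. Put $\Lambda=\omega(y_1)(y_2-y_1)^{3/2}$. Then $\Res_{y_1}q=\partial_{y_1}\Lambda^{-4/3}$, and $\Lambda\,\partial_{y_1}\Lambda^{-4/3}=4\,\partial_{y_1}\Lambda^{-1/3}$. The other residue is symmetric. We obtain
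\[
\Delta\,(J_G+J_S)=m\,(\partial_{y_1}Q_1+\partial_{y_2}Q_2),\qquad
Q_1=\frac{\omega(y_1)^{-1/3}\omega(y_2)}{(y_2-y_1)^{1/2}},\quad Q_2=\frac{\omega(y_2)^{-1/3}\omega(y_1)}{(y_2-y_1)^{1/2}} .
\]

Fix $d'\in(d,u)$ and apply the divergence theorem on $\{d<y_1<d',\ y_1<y_2<u\}$. The flux through the diagonal vanishes, because $Q_1-Q_2=O((y_2-y_1)^{1/2})$. The flux through $y_2=u$ vanishes, because $Q_2=O((u-y_2)^{1/4})$. So the integral of $\Delta\,(J_G+J_S)$ over this region is $m(\mathsf a(d')-\mathsf a(d))$, where
\[
\mathsf a(x)=\omega(x)^{-1/3}\int_x^u\omega(y)(y-x)^{-1/2}dy .
\]
As $d'\uparrow u$, we have $\mathsf a(d')\to B_1(w-u)^{2/3}(v-u)^{1/6}(z-u)^{-4/3}$. Multiply by $k(z)$ and integrate over $z>b$. This limit gives $B_1D$, and $\mathsf a(d)$ gives $A$.
\end{proof}

We can now define the two observables:
\begin{equation}\label{eq:P}
P^L=\frac{B_1G+mB_1A-F}{mB_1^2B_2},\qquad P^R=-\frac{F+B_1S}{mB_1^2B_2}.
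\end{equation}

\begin{corollary}\label{cor:P}
The function $P^L$ is smooth on $O_L$, and $P^R$ is smooth on $O_R$. For $u<w<v$,
\[
\cA P^L=\cA P^R=0,\qquad P^L-P^R=D/B_2 .
\]
Both functions extend continuously to $\{d<u\le w\le v<b,\ u<v\}$, and they agree when $w=u$ or $w=v$. On this set they are bounded as long as $\ell=(u-d)/(b-u)$ is bounded.
\end{corollary}

\begin{proof}
The formula for $P^L-P^R$ is Proposition~\ref{prop:glue}. The rest follows from Lemmas~\ref{lem:bounds} and~\ref{lem:smooth}, Proposition~\ref{prop:pde}, and the smoothness of $S$.
\end{proof}

\section{Fusion}\label{sec:fusion}

In this section we compute $\P[\cE]$ by letting $u,w,v$ collide. The answer involves the integral
\begin{equation}\label{eq:I}
\begin{aligned}
I(\lambda)={}&\iint_{0<s<z<\lambda}ds\,dz\,(sz)^{2/3}(z-s)^{8/3}\\
&\times\iiint_{x_3<0<x_2<x_1<1}\prod_{i=1}^3\frac{|x_i|^{-1/2}\,dx_i}{(1-sx_i)^2(1-zx_i)^2}\prod_{i<j}(x_i-x_j)^{3/2}.
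\end{aligned}
\end{equation}

\begin{proposition}\label{prop:fused}
We have
\begin{equation}\label{eq:fused}
\P[\cE]=\frac1m\Big(\log\frac1{1-\lambda}-\frac{I(\lambda)}{B_1^2B_2}\Big).
\end{equation}
\end{proposition}

The proof uses three limits of the observables. The first two correspond to the two ways of stopping at time $\tau$, and the third to time $0$.

\begin{lemma}\label{lem:limits}
In normalized coordinates, the following hold.
\begin{enumerate}
\item[(i)] If $w+\ell\to0$ and $w/v\to0$, then $P^L\to0$ and $P^R\to0$.
\item[(ii)] If $\varepsilon\to0$, $\theta\to0$ and $\ell\to\ell_*\in[0,\infty)$, then $P^L\to1$ and $P^R\to0$.
\item[(iii)] If $v=w\to0$ and $\ell\to\lambda/(1-\lambda)$, then $P^R$ tends to the right side of~\eqref{eq:fused}.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:bounds} and $P^R=P^L-D/B_2$. For the other parts, define
\[
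\Theta(\ell,w)=w^{1/2}\int_1^\infty z(z-w)\iint_{0<\eta_2<\eta_1<\ell}(\eta_1-\eta_2)^{3/2}\prod_{i=1}^2\frac{d\eta_i}{\eta_i^{3/4}(w+\eta_i)^{3/4}(z+\eta_i)^2}\,dz .
\]
Setting $v=w$ in~\eqref{eq:S} gives $S=-B_2\Theta(\ell,w)$.

(ii) At $\varepsilon=\theta=0$, the measure~\eqref{eq:near} is a product of two beta integrands, with total mass $B_1B_2$. The remaining factors of $F$ no longer depend on $\alpha$ or $\xi$, and they integrate to $\Theta(\ell,1)$. So $F\to B_1B_2\Theta(\ell_*,1)$ by Lemma~\ref{lem:bounds}.

For $\frac12\le w\le s\le v<1\le z$, we have $|R(s)|+|R'(s)|\le Cz(z-w)^{5/3}$. Hence $\mathcal R+B_2R(w)\to0$, and the integrand of~\eqref{eq:S} is dominated by $Cz^{-5/3}(z-1)^{-1/3}(\eta_1\eta_2)^{-3/4}$. It follows that $S\to-B_2\Theta(\ell_*,1)$, and so $P^R\to0$. By~\eqref{eq:Dxi}, $D\to B_2$. Thus $P^L\to1$.

(iii) Substitute $\eta_2=w\rho$ in $\Theta$. Then
\[
w^{1/2}\eta_2^{-3/4}(w+\eta_2)^{-3/4}d\eta_2=\rho^{-3/4}(1+\rho)^{-3/4}d\rho,
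\]
which has mass $B_1$ on $(0,\infty)$. The two factors $(\eta_1-\eta_2)^{3/2}\eta_1^{-3/4}(w+\eta_1)^{-3/4}$ and $z(z-w)(z+\eta_2)^{-2}$ are at most $1$ and tend to $1$. Therefore
\[
\Theta(\ell,w)\to B_1\int_1^\infty\int_0^{\lambda/(1-\lambda)}\frac{d\eta_1\,dz}{(z+\eta_1)^2}=B_1\log\frac1{1-\lambda}.
\]

By Lemma~\ref{lem:bounds}, $F$ tends to its value at $\varepsilon=\theta=1$, that is, at $u=w=v=a$. This value is
\begin{equation}\label{eq:Ffused}
\int Z\,d\by\,ds\,dz\quad\text{over}\quad d<y_1<y_2<a<y_3<b<s<z<c,
\end{equation}
with $c=\infty$. Here $a$ and $b$ have charge $-1$, the $y_i$ have charge $3$, and $s,z$ have charge $-4$. The exponents attached to each integration variable add up to $-2$, and those attached to $a$, or to $b$, add up to $0$. So~\eqref{eq:Ffused} is invariant under M\"obius maps. Send $(a,b,c,d)$ to $(\infty,0,\lambda,1)$ and substitute $y_i=1/x_i$. The result is $I(\lambda)$. Inserting the limits of $F$ and $S$ into~\eqref{eq:P} proves (iii).
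\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fused}]
For $0<t<\tau$, put $M_t=P^L(\bx_t)$ if the last boundary visit of $\gamma[0,t]$ lies to the left of $a$. Otherwise put $M_t=P^R(\bx_t)$. By~\eqref{eq:monotone}, the ratio $\ell_t=(u_t-d_t)/(b_t-u_t)$ decreases from $\lambda/(1-\lambda)$. Corollary~\ref{cor:P} then shows that $|M_t|$ is bounded by a deterministic constant. The process switches between the two functions only when $w_t\in\{u_t,v_t\}$, where they agree. So $M$ is continuous.

Let $t_n=\inf\{t\ge1/n:w_t=v_t\}$. By fact (c) in Section~\ref{sec:sle}, $t_n\to0$ a.s. On $\{t_n<\tau\}$ there are only finitely many switches in $[t_n,\tau)$, since $v_t-u_t\ge v_{t_n}-u_{t_n}>0$ and the processes are continuous up to time $\tau$.

From a visit to the right until the next visit to the left, $\bx_t$ stays in $O_R$, where $P^R$ is smooth. It\^o's formula applies, and the drift $\cA P^R(\bx_t)$ vanishes for Lebesgue-a.e.\ $t$ by fact (a). The same holds for $P^L$ during the other periods. So $M$ is a bounded local martingale on each period, and hence a martingale on $[t_n,\tau)$.

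Let $t\uparrow\tau$. By Lemma~\ref{lem:exit} and~\eqref{eq:monotone}, we are in case (i) of Lemma~\ref{lem:limits} if $\gamma(\tau)<d$, and in case (ii) if $\gamma(\tau)>b$. Therefore $M_t\to\mathbf 1_\cE$, and optional stopping gives
\[
\P[\cE,\ t_n<\tau]=\E\big[P^R(\bx_{t_n})\mathbf 1_{t_n<\tau}\big].
\]
As $n\to\infty$, we have $\bx_{t_n}\to(d,a,a,a,b)$ with $w_{t_n}=v_{t_n}$. Lemma~\ref{lem:limits}(iii) and bounded convergence finish the proof.
\end{proof}

\section{Identification of solutions}\label{sec:identify}

\subsection{Proof of Theorem~\ref{thm:sle}}

Since $2/m=\sqrt3/4\pi$ and $B_1^2=\pi\Gamma(\frac14)^2/\Gamma(\frac34)^2$, Theorem~\ref{thm:sle} follows from Proposition~\ref{prop:fused} and the next decomposition.

\begin{proposition}\label{prop:frobenius}
For $\lambda\in(0,1)$,
\[
\frac{I(\lambda)}{B_1^2B_2}=\frac{9\pi^2}{140\,B_1^2}\,V_{5/2}(\lambda)+\frac{V_6(\lambda)}{294294}.
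\]
\end{proposition}

\begin{proof}
Fix $s,z,x_1,x_2$ in~\eqref{eq:I}. The remaining integral is $\int_{-\infty}^0|q(x)|\,dx$, where now
\[
q(x)=x^{-1/2}(x-x_1)^{3/2}(x-x_2)^{3/2}(1-sx)^{-2}(1-zx)^{-2}.
\]
Take the branch that is holomorphic in $\hH$ and positive for $x>x_1$. Its phase is $-i$ on $(x_2,x_1)$, $-1$ on $(0,x_2)$, and $i$ on $(-\infty,0)$. It is $O(|x|^{-3/2})$ at infinity, so its integral along $\R$, passing above the two poles, is zero. Taking imaginary parts gives
\begin{equation}\label{eq:split}
\int_{-\infty}^0|q|=\int_{x_2}^{x_1}|q|+\pi\Res_{1/z}q+\pi\Res_{1/s}q .
\end{equation}

\emph{The first term.} It contributes the integral of the absolute value of the integrand of~\eqref{eq:I}, with the three $x_i$ ordered in $(0,1)$. After rescaling $s$ and $z$ by $\lambda$, this is
\[
\tfrac16B(\tfrac53,\tfrac{11}3)\,\mathcal S\,V_6(\lambda),\qquad
\mathcal S=\iiint_{0<x_3<x_2<x_1<1}\prod_ix_i^{-1/2}\prod_{i<j}(x_i-x_j)^{3/2}\,d\bx .
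\]
Selberg's formula~\cite{Sel44} gives
\[
\mathcal S=\prod_{j=0}^2\frac{\Gamma(\frac12+\frac{3j}4)\,\Gamma(1+\frac{3j}4)\,\Gamma(\frac{3(j+1)}4)}{\Gamma(3+\frac{3j}4)\,\Gamma(\frac34)}=\frac{B_1^2}{2156}.
\]
Also $B(\frac53,\frac{11}3)=\frac4{91}B_2$. So the first term contributes $B_1^2B_2V_6/294294$.

\emph{The residues.} Put $\Lambda_s(y)=y^{-1/2}(y-s)^{-2}\prod_{i=1}^2(1-yx_i)^{3/2}$. The substitution $x=1/y$ shows that $\Res_{1/z}q=-\Lambda_s'(z)$. The other factors of~\eqref{eq:I} that contain $z$ have product $\Lambda_s(z)^{-4/3}$. Moreover,
\[
-\Lambda_s(z)^{-4/3}\Lambda_s'(z)=3\,\partial_z\Lambda_s(z)^{-1/3},\qquad
\Lambda_s(z)^{-1/3}=z^{1/6}|z-s|^{2/3}\prod_{i=1}^2(1-zx_i)^{-1/2}.
\]
Integrating over $z\in(s,\lambda)$ gives $3\Lambda_s(\lambda)^{-1/3}$. In the same way, the residue at $1/s$ gives $3\,\partial_s\Lambda_z(s)^{-1/3}$, whose integral over $s\in(0,z)$ is zero. All these integrals converge absolutely. So the two residues in~\eqref{eq:split} contribute
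\[
3\pi\lambda^{1/6}\int_0^\lambda\big(s(\lambda-s)\big)^{2/3}\iint_{0<x_2<x_1<1}(x_1-x_2)^{3/2}\prod_{i=1}^2\frac{x_i^{-1/2}\,dx_i}{(1-\lambda x_i)^{1/2}(1-sx_i)^2}\,ds .
\]
We have $B(\frac53,\frac53)=\frac17B_2$ and
\[
\iint_{0<x_2<x_1<1}(x_1x_2)^{-1/2}(x_1-x_2)^{3/2}dx_1dx_2=\tfrac25B(\tfrac12,\tfrac52)=\tfrac{3\pi}{20}.
\]
Hence this contribution equals $\frac{9\pi^2}{140}B_2V_{5/2}(\lambda)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ode}}

We use two facts from the representation theory of the Virasoro algebra at central charge $\frac12$.

First, a Verma module has at most one singular vector at each level, up to a scalar~\cite{FF90}. The module of highest weight $1$ has one at level $10$, which we write as $\chi_{10}$ applied to the highest weight vector. This module embeds in the module of highest weight $0$ through $L_{-1}$. So we may take $\chi_{11}=\chi_{10}L_{-1}$.

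Second, for $\sigma\in\R$ and $n\ge1$, the operators
\begin{equation}\label{eq:fock}
\mathsf L_{-n}=\frac1{12}\sum_{i=1}^{n-1}p_ip_{n-i}+\frac{n-1-2\sigma}{12}\,p_n+\sum_{k\ge1}k\,p_{k+n}\frac{\partial}{\partial p_k}
\end{equation}
on $\C[p_1,p_2,\dots]$ are the lowering operators of the Fock module of highest weight $h(\sigma)$. Consider the module map from the Verma module of weight $h(\sigma)$ that sends the highest weight vector to $1$. By the determinant formula for Fock modules~\cite{TK86,Fre92}, it fails to be injective at level $N$ exactly when
\[
\sigma=2(j-1)-\tfrac32(i-1)\quad\text{for some integers } i,j\ge1\text{ with } ij\le N .
\]
For $\sigma=-4$, the smallest such level is $10$, attained at $(i,j)=(5,2)$. The kernel is a submodule, so its elements of lowest level are singular. Hence
\begin{equation}\label{eq:vanish}
\chi_{10}(\mathsf L_{-1},\mathsf L_{-2},\dots)\,1=0\qquad\text{for }\sigma=-4 .
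\end{equation}

\begin{lemma}\label{lem:null}
Let $Z$ be a product~\eqref{eq:Z} in which the point $c$ has charge $-4$ and the other points $x_j$ have arbitrary charges. Put
\[
\widehat\cL_{-n}=\sum_j\Big((n-1)h(\sigma_j)(x_j-c)^{-n}-(x_j-c)^{1-n}\partial_{x_j}\Big).
\]
Then $\chi_{10}(\widehat\cL_{-1},\widehat\cL_{-2},\dots)Z=0$.
\end{lemma}

\begin{proof}
Put $p_k=\sum_j\sigma_j(x_j-c)^{-k}$. Using
\[
\frac{x^{1-n}-y^{1-n}}{x-y}=-\sum_{i=1}^{n-1}x^{-i}y^{i-n},
\]
we find that $\widehat\cL_{-n}(Z\,Q)=Z\,\mathsf L_{-n}Q$ for every polynomial $Q$ in the $p_k$, with $\sigma=-4$ in~\eqref{eq:fock}. Now apply~\eqref{eq:vanish}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
Let $d<a<b<c$ be finite. On functions of $\lambda$ we have $\cL_{-1}=\partial_c$. To show that $X$ solves~\eqref{eq:ode}, it therefore suffices to show that $\chi_{10}(\cL)$ annihilates $\partial_c\log\frac1{1-\lambda}$ and $\partial_cI(\lambda)$.

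The first of these is $\int_d^a(c-y)^{-2}dy$. The second is the integral~\eqref{eq:Ffused} with $z$ set equal to $c$. So both are integrals of a product $Z$ in which $c$ has charge $-4$, the points $a,b,d$ have weight $0$, and the integration variables have weight $1$.

In the second integral, $s$ ranges over $(b,c)$, and the integrand contains $(c-s)^{8/3}$. Replace this range by a path that runs from $b$ to a point just left of $c$, circles $c$ once, and returns to $b$. This multiplies the integral by $1-e^{16\pi i/3}\ne0$. All integration variables now stay away from $c$. Lemma~\ref{lem:transport}, with $x_0=c$, still applies: the flow is holomorphic near the path and carries it to a homotopic one.

For a variable $y$ of weight $1$, the corresponding term of $\widehat\cL_{-n}f$ is $-\partial_y((y-c)^{1-n}f)$. So Lemma~\ref{lem:transport} says that
\[
\cL_{-n}\int Z\,Q=\int\widehat\cL_{-n}(Z\,Q)
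\]
for every polynomial $Q$ in the $p_k$. The new integrand has the same form, so we can iterate. By Lemma~\ref{lem:null}, $\chi_{10}(\cL)$ annihilates both integrals. Thus $\log(1-\lambda)$, $I$ and $X$ solve~\eqref{eq:ode}.

Reflecting the real line and exchanging $b$ with $d$ sends $\lambda$ to $1-\lambda$ and $\cL_{-n}$ to $(-1)^n\cL_{-n}$. So $X(1-\lambda)$ is also a solution. Constants are solutions as well, and hence so is $\pi_{hv}$.

Finally, the equation has rational coefficients. Analytic continuation around $0$ changes the sign of $V_{5/2}$ and fixes $V_6$. By Proposition~\ref{prop:frobenius}, each of them is therefore a solution. By~\eqref{eq:V}, they are the Frobenius solutions with exponents $\frac52$ and $6$.
\end{proof}

\appendix

\section{Discrete convergence}\label{app:discrete}

The dual edges that separate unequal spins form loops and boundary-to-boundary arcs, which we orient with plus spins on their left. Where four such edges meet, one must choose a rule. With the rule of turning left, each arc has a nearest-neighbor plus path on its left and a $\star$-path of minus spins on its right. With the rule of turning right, the two types of path are exchanged.

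The leftmost explorer from $a$ to $c$ is the interface obtained with the first rule when the exterior is declared plus along $[cd]\cup[da]$ and minus along $[ab]\cup[bc]$. It consists of arcs and of stretches of the boundary. The rightmost explorer is defined in the same way with the second rule. We use the following results of~\cite{BDH16}, numbered as in the arXiv version.
\begin{enumerate}
\item[(D1)] The probabilities $\P^\delta[\sH^+]$ and $\P^\delta[\sH^{+\star}]$ converge to the same limit (Theorem 1).
\item[(D2)] Both explorers converge in law to $\gamma$, in the uniform topology up to reparametrization (Theorem 4 and Remark 7).
\item[(D3)] In a coupling where the curves converge a.s., every time at which $\gamma$ is on the boundary is a limit of boundary times of the discrete explorers (Lemma 16). This is stated there for the leftmost explorer. The rightmost case follows by reflection and spin flip.
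\end{enumerate}

\begin{proposition}\label{prop:discrete}
We have $\lim_{\delta\to0}\P^\delta[\sH^+\cap\sH^{-\star}]=2\,\P[\cE]$.
\end{proposition}

\begin{proof}
Use the rule of turning left, and call an arc a \emph{wall} if it joins the left and right sides. A wall is bordered by a plus crossing and by a minus $\star$-crossing. Conversely, any two such crossings are separated by a wall. So $\sH^+\cap\sH^{-\star}$ is the event that a wall exists.

Walls are ordered from bottom to top. Let $\cE^\delta$ be the event that the lowest wall runs from left to right, so that it has plus spins above it. Let $\widehat\cE^\delta$ be the same event for the rule of turning right. A global spin flip maps the event that the lowest wall runs from right to left onto $\widehat\cE^\delta$. Hence
\[
\P^\delta[\sH^+\cap\sH^{-\star}]=\P^\delta[\cE^\delta]+\P^\delta[\widehat\cE^\delta].
\]
We show that $\P^\delta[\cE^\delta]\to\P[\cE]$. The argument for $\widehat\cE^\delta$ is the same, with the rightmost explorer.

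Let $\gamma^\delta$ be the leftmost explorer, and let $\tau^\delta$ be its first time on $[bc]\cup[cd]$. We claim that $\cE^\delta$ holds if and only if $\gamma^\delta$ arrives at time $\tau^\delta$ along a wall from the left side to the right side.

Suppose that it arrives along such a wall. The spins on its right since its last visit to the bottom side form a minus $\star$-path. This path joins the bottom side to the lower side of the wall. So there is no plus crossing below the wall, and hence no lower wall.

Conversely, suppose that the lowest wall runs from left to right. Then there is no plus crossing below it. The spins on the left of $\gamma^\delta$ since its last visit to the left side form a plus path. So $\gamma^\delta$ cannot reach the right side while it is strictly below the wall. It cannot cross the wall either. It must therefore reach the starting point of the wall and follow it. This proves the claim.

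Now couple the curves so that $\gamma^\delta\to\gamma$ uniformly a.s. Let $\sigma$ and $\sigma^\delta$ be the last boundary times before $\tau$ and $\tau^\delta$. By Section~\ref{sec:sle}, $\gamma(\tau)\notin\{b,c,d\}$, $0<\sigma<\tau$, and $\gamma(\sigma)\notin\{a,b,d\}$. Uniform convergence gives $\liminf\tau^\delta\ge\tau$, and (D3) gives $\limsup\tau^\delta\le\tau$. Also by (D3), $\liminf\sigma^\delta\ge\sigma$.

For small $\delta$, the explorer has no boundary time in a given compact subset of $(\sigma,\tau)$. A boundary time close to $\tau$ would lie on $[bc]\cup[cd]$, so it cannot precede $\tau^\delta$. Hence $\sigma^\delta\to\sigma$. By the claim, $\mathbf 1_{\cE^\delta}\to\mathbf 1_\cE$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first limit follows from Proposition~\ref{prop:discrete} and Theorem~\ref{thm:sle}. Relabeling the corners gives $\P^\delta[\sV^+\cap\sV^{-\star}]\to X(1-\lambda)$.

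By planar duality, the complement of $\sV^+$ is $\sH^{-\star}$, and the complement of $\sH^+$ is $\sV^{-\star}$. Therefore
\[
2\,\P^\delta[\sH^+\cap\sV^+]=\P^\delta[\sH^+]+\P^\delta[\sV^+]-\P^\delta[\sH^+\cap\sH^{-\star}]-\P^\delta[\sV^+\cap\sV^{-\star}].
\]
By duality and spin flip, $\P^\delta[\sV^+]=1-\P^\delta[\sH^{+\star}]$. So the first two terms add up to $1+o(1)$ by (D1). This proves~\eqref{eq:watts}.
\end{proof}

\end{document}
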